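\documentclass[11pt,leqno]{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{{\rm ul}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\allowdisplaybreaks[3]
\title{Spectral and Nonlinear Modulational Stability of All Smooth\\ Wave Trains in the Camassa-Holm Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the smooth periodic traveling waves of the Camassa-Holm (CH) equation under perturbations that do not share their period.
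Johnson \& Oregero proved that, if such a wave is non-degenerate and its Whitham modulation system is strictly hyperbolic, then the $L^2(\R)$-spectrum
of the linearization is purely imaginary near the origin. We remove these hypotheses and show that, for every smooth wave train, the whole spectrum
is the imaginary axis. This is a consequence of a nonlinear result: every smooth wave train is stable for all time, up to a modulation of its phase,
under perturbations that are small in the energy space $H^1(\R)$. The result holds for conservative weak solutions, hence through wave breaking, and it is false without the modulation.
We obtain the same estimate for subharmonic perturbations, uniformly in their period, and we control non-decaying perturbations of size $\eps$ up to times of order $\eps^{-2}$.
The proofs rest on a local conservation law whose density is pointwise positive near the wave.
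\end{abstract}

\section{Introduction}

This paper concerns the periodic traveling waves, or wave trains, of the Camassa-Holm (CH) equation
\begin{equation}\label{e:ch}
u_t-u_{txx}+3uu_x=2u_xu_{xx}+uu_{xxx}.
\end{equation}
This is a bi-Hamiltonian equation \cite{FF81} that models unidirectional waves on shallow water \cite{CH93,CL09}.
Its energy space is $H^1$. Smooth solutions can break in finite time \cite{CE98}, but they can be continued beyond breaking
as conservative weak solutions \cite{BC07,HR07,HR08}.

The smooth wave trains $u(x,t)=\phi(x-ct)$ form, up to translation, a three-parameter family, and their stability under co-periodic perturbations is well studied.
Lenells \cite{L05} used the Lax pair to prove orbital stability for periodic data in $H^3$ with $u_0-u_0''>0$.
Geyer, Martins, Natali and Pelinovsky \cite{GMNP22} derived a variational criterion for spectral and orbital stability. They proved stability in part of the
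existence region and checked the criterion numerically in all of it. See also \cite{EJ24}.

Less is known for localized perturbations, which can modulate the wave over many periods. The formal description of such modulations is Whitham's theory \cite{W74},
and Abenda and Grava \cite{AG05} showed that the Whitham system for \eqref{e:ch} is always hyperbolic, though not always strictly so.
Johnson and Oregero \cite{JO24} related this system rigorously to the linearization of \eqref{e:ch} about $\phi$, which in the traveling frame is
\begin{equation}\label{e:A}
\mathcal A[\phi]=(1-\partial_x^2)^{-1}\partial_x\mathcal L[\phi],\qquad
\mathcal L[\phi]=-\partial_x(c-\phi)\partial_x+c-3\phi+\phi''.
\end{equation}
Their main result, \cite[Theorem 1.1]{JO24}, assumes that nearby waves are parameterized by frequency, mass and momentum, together with two further non-degeneracy
conditions on the co-periodic problem. It states that if the Whitham system is strictly hyperbolic at $\phi$, then the $L^2(\R)$-spectrum of $\mathcal A[\phi]$ is
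purely imaginary in a neighborhood of the origin. This leaves open the degenerate waves, the spectrum away from the origin, and the nonlinear problem.

For the cnoidal waves of the Korteweg-de Vries (KdV) equation the corresponding questions have been answered. These waves are spectrally stable \cite{BD09},
orbitally stable under subharmonic perturbations \cite{DK10,ND10}, and linearly stable \cite{R18} in the space-modulated sense of \cite{JNRZ14}.
Recently, Bukieda and de Rijk \cite{BdR26} proved their nonlinear stability, up to phase modulation, under perturbations in $H^3(\R)$ that are small in $H^2(\R)$.
Their proof uses a Floquet-Bloch analysis of the second variation of a higher-order energy. It is the closest nonlinear result to ours, and
the form of the estimate \eqref{e:main} below follows theirs. We know of no earlier result of this kind for the quasilinear equation \eqref{e:ch}.

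\medskip

Our aim is to settle these questions for all smooth wave trains of the CH equation, and to do so in the energy space. Since smallness in $H^1$ does not bound the slope,
we work with conservative weak solutions (see Definition \ref{d:cons}). Our main result is the following.

\begin{theorem}\label{T:main}
Let $\phi$ be any smooth, non-constant periodic traveling wave of \eqref{e:ch}, with speed $c>0$ and fundamental period $T$.
There exist $\eps_0,C>0$, depending only on $\phi$, such that the following hold.
\begin{itemize}
\item[(i)] {\rm (Spectral stability.)} We have $\sigma_{L^2(\R)}(\mathcal A[\phi])=i\R$, and
$\|e^{t\mathcal A[\phi]}\|_{L^2(\R)\to L^2(\R)}\le C(1+|t|)$ for all $t\in\R$.

\item[(ii)] {\rm (Nonlinear modulational stability.)} Let $\Omega=\R$, or let $\Omega=\R/NT\ZM$ for any integer $N\ge1$. Let
$u_0=\phi(\cdot+\psi_0)+v_0$, where $\psi_0,v_0\in H^1_\loc(\Omega)$ are real valued and
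\[
\eps:=\|v_0\|_{H^1(\Omega)}+\|\psi_0'\|_{L^2(\Omega)}\le\eps_0.
\]
Then \eqref{e:ch} has a conservative solution on $\Omega\times[0,\infty)$ with initial data $u_0$. For every such solution $u$ there is a continuous
$\psi:\Omega\times[0,\infty)\to\R$ such that
\begin{equation}\label{e:main}
\big\|u(\cdot+ct,t)-\phi(\cdot+\psi(\cdot,t))\big\|_{H^1(\Omega)}+\|\psi_x(t)\|_{H^1(\Omega)}+\frac{\|\psi(t)-\psi_0\|_{L^2(\Omega)}}{1+t}\le C\eps
\end{equation}
for all $t\ge0$, and $\|\psi_t(t)\|_{L^2(\Omega)}\le C\eps$ for almost every $t$.

\item[(iii)] {\rm (Sharpness.)} For every $\eps\in(0,\eps_0]$ and $t>0$ there is a $v_0\in C_c^\infty(\R)$ with $\|v_0\|_{H^1(\R)}=\eps$ such that every
global conservative solution with initial data $\phi+v_0$ satisfies
\[
\|u(\cdot+ct,t)-\phi\|_{L^2(\R)}\ge\eps t/C.
\]
\end{itemize}
\end{theorem}

Part (i) extends the stability conclusion of \cite[Theorem 1.1]{JO24} to every wave and to the whole spectral plane.
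Part (ii) requires no sign condition on $u_0-u_0''$, and it allows an initial phase $\psi_0$ that is unbounded or has different limits at $\pm\infty$.
The method also applies to data with no decay at all, which we measure in the uniformly local norms
$\|f\|_{H^k_\ul}:=\sup_{y\in\R}\|f\|_{H^k(y,y+1)}$.

\begin{theorem}\label{T:ul}
Let $\phi$ be as in Theorem \ref{T:main}. There exist $\eps_0,C>0$ such that the following holds. If $u_0=\phi(\cdot+\psi_0)+v_0$ and $t_*>0$ satisfy
\[
\eps:=\|v_0\|_{H^1_\ul}+\|\psi_0'\|_{L^2_\ul}\le\frac{\eps_0}{\sqrt{1+t_*}},
\]
then \eqref{e:ch} has a conservative solution on $\R\times[0,t_*]$ with initial data $u_0$. Every such solution satisfies the estimates of Theorem \ref{T:main}(ii) on $[0,t_*]$,
with uniformly local norms on the left and $C\eps\sqrt{1+t}$ on the right.
\end{theorem}

\begin{remark}
For $\Omega=\R/NT\ZM$, the estimate \eqref{e:main} and Poincar\'e's inequality give
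\[
\sup_{t\ge0}\,\inf_{\theta\in\R}\|u(t)-\phi(\cdot+\theta)\|_{H^1(0,NT)}\le CN\eps.
\]
Thus every smooth wave train is orbitally stable in the energy space under all subharmonic perturbations.
\end{remark}

\begin{remark}
By (iii), the phase modulation in \eqref{e:main} cannot be omitted, and the factor $1+t$ cannot be replaced by any $o(t)$.
In particular, the uniform bound $\|\psi(t)\|_{L^2}\le C\eps(1+t)^{1/2}$, which is conjectured for KdV in \cite{BdR26}, fails for the CH equation.
We make no claim about decay in time, or about uniformity of the constants in $\phi$.
\end{remark}

We now describe the proof. We introduce a defect $\rho(x,t)\ge0$ that measures how far $u$ is from solving the profile equation at the point $x$.
We then show that solutions near the wave satisfy a local conservation law
\begin{equation}\label{e:intro_law}
\mathcal D_t=\mathcal F_x,\qquad C^{-1}\rho^2\le\mathcal D\le C\rho^2,\qquad|\mathcal F|\le C\left(\rho^2+(1-\partial_x^2)^{-1}\rho^2\right).
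\end{equation}
The density $\mathcal D$ is obtained from a higher conserved density of \eqref{e:ch} by subtracting the pull-back of a closed one-form on the phase plane.
Its positivity reduces to one elementary inequality for the roots of a cubic, namely \eqref{e:key}, which holds for every wave.
Because \eqref{e:intro_law} is pointwise, it applies equally to localized, periodic and non-decaying perturbations. It needs neither the Lax pair nor a spectral decomposition.

Two of the ideas involved are well known. Higher conserved quantities were used as Lyapunov functionals by Maddocks and Sachs \cite{MS93} and, for periodic waves,
in \cite{BdR26,DK10,GP15,ND10}. In particular, Gallay and Pelinovsky \cite{GP15} proved positivity of such a second variation directly for the defocusing NLS equation.
Subtracting a closed form to make a Lagrangian pointwise non-negative is the classical method of Hilbert and Carath\'eodory in the calculus of variations; see
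\cite{B07} for a version near hyperbolic periodic orbits. What is new here is the construction of \eqref{e:intro_law}, its validity for $H^1$ solutions, and its use for modulational stability.

\medskip

The paper is arranged as follows. Section \ref{s:basic} collects the facts about wave trains and conservative solutions that we need.
In Section \ref{s:law} we derive the higher conservation law, and in Section \ref{s:positive} we turn it into \eqref{e:intro_law} and show that the defect stays small.
Theorems \ref{T:main} and \ref{T:ul} are proved in Section \ref{s:proof}. Appendix \ref{a:exist} contains the local existence theory for non-decaying data.

\section{Wave Trains and Conservative Solutions}\label{s:basic}

In this section we put the profile equation in a convenient form, and we fix our function spaces and our notion of solution.
Throughout, $C$ and the constants implied by $\cO(\cdot)$ depend only on $\phi$.

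\subsection{The Periodic Traveling Waves}

We recall the following from \cite[Section 2]{GMNP22} or \cite[Section 2.1]{JO24}. A smooth, non-constant periodic traveling wave with speed $c>0$ satisfies $\phi<c$ and
\[
\frac12(\phi')^2=E+\frac12\phi^2-\frac{a}{c-\phi}
\]
for some constants $a$ and $E$, and it oscillates between two simple roots of the right-hand side. Hence $Z:=c-\phi>0$ satisfies
\begin{equation}\label{e:profile}
Z(Z')^2=R(Z),\qquad(ZZ')'=\tfrac12(Z')^2+\tfrac12R'(Z),\qquad R(z):=z(c-z)^2+2Ez-2a.
\end{equation}
Let $[z_1,z_2]$ be the range of $Z$. The monic cubic $R$ has simple roots at $z_1$ and $z_2$ and is positive between them, so
\begin{equation}\label{e:roots}
R(z)=(z-z_1)(z_2-z)(z_3-z),\qquad0<z_1<z_2<z_3.
\end{equation}
After a translation we may assume $Z(0)=z_1$. Then $Z$ is even and strictly increasing on $[0,T/2]$, with $Z(T/2)=z_2$. In particular,
\begin{equation}\label{e:Zhat}
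\widehat Z:=\int_0^TZ(x)e^{-2\pi ix/T}dx=-\frac T\pi\int_0^{T/2}Z'(x)\sin(2\pi x/T)\,dx\ne0.
\end{equation}

\subsection{Function Spaces}

We treat three settings at once: the line, the circle $\R/NT\ZM$, and the uniformly local spaces. Functions on the circle are regarded as periodic functions on $\R$.
We write $\|\cdot\|_k$ for the norm of $H^k(\R)$, $H^k(\R/NT\ZM)$ or $H^k_\ul$, respectively. We set $\Lambda(t)=1$ in the first two settings and $\Lambda(t)=\sqrt{1+t}$ in the third.

Let $G=(1-\partial_x^2)^{-1}$ denote convolution with $\frac12e^{-|x|}$. For $f\in L^1_\ul$ we have $|\partial_xGf|\le G|f|$ and $\partial_x^2Gf=Gf-f$.
For $r\in L^2_\ul$ we write $\bar r:=(G(r^2))^{1/2}$. Since the kernel of $G$ has mass one and decays exponentially,
\begin{equation}\label{e:G}
G|r|\le\bar r,\qquad\|r\|_{L^2_\ul}+\|\bar r\|_{L^\infty}+\|\bar r\|_0\le C\|r\|_0
\end{equation}
in each setting, with $C$ independent of $N$.

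\subsection{Conservative Solutions}

With $\cP:=G(u^2+\frac12u_x^2)$, smooth solutions of \eqref{e:ch} with bounded derivatives satisfy
\begin{equation}\label{e:weak}
u_t+uu_x+\cP_x=0,\qquad(u_x^2)_t+(uu_x^2)_x=2(u^2-\cP)u_x.
\end{equation}
As in \cite{BCZ15,BC07}, a weak solution is called conservative if it satisfies both of these equations. The precise definition is as follows.

\begin{definition}\label{d:cons}
A conservative solution on $[0,t_*]$ with data $u_0\in H^1_\ul$ is a continuous function $u$ on $\R\times[0,t_*]$, with $u(0)=u_0$ and $\sup_t\|u(t)\|_{H^1_\ul}<\infty$,
such that the first equation in \eqref{e:weak} holds in distributions and, for almost every $t$,
\begin{equation}\label{e:energy}
\int\chi u_x^2(t)\,dx=\int\chi(u_0')^2dx+\int_0^t\!\!\int\left(\chi'uu_x^2+2\chi(u^2-\cP)u_x\right)dx\,dt'\quad\text{for all }\chi\in C_c^\infty(\R).
\end{equation}
The times at which \eqref{e:energy} holds are called regular, and they form a set $\cR\ni0$. A global conservative solution is one that is conservative on every $[0,t_*]$.
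\end{definition}

A conservative solution is weakly continuous in time with values in $H^1_\loc$. By \eqref{e:energy}, its restriction to $\cR$ is strongly continuous in $H^1_\loc$.
Consequently $\cP$ and $\cP_x$ are continuous on $\R\times\cR$. Note also that two conservative solutions can be concatenated at a regular time of the first.

The next result is a routine adaptation of the Lagrangian construction in \cite{BC07,HR07}. Since our data neither decay nor are periodic, we prove it in Appendix \ref{a:exist}.
We will not need uniqueness, because our estimates apply to all conservative solutions.

\begin{proposition}\label{P:exist}
For each $M>0$ there is a $\tau_M>0$ such that every $u_0$ with $\|u_0\|_{H^1_\ul}\le M$ generates a conservative solution on $[0,\tau_M]$, which inherits every period of $u_0$.
\end{proposition}

\section{A Higher Conservation Law}\label{s:law}

In this section we derive the conservation law on which the proof is based. Throughout, $u$ is a conservative solution on $[0,t_*]$, and no smallness is assumed.

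\subsection{The Equation in Traveling Coordinates}

We pass to the frame moving with speed $c$ and define
\[
z(x,t):=c-u(x+ct,t),\qquad p:=-\cP_x,\qquad q:=\tfrac12z^2+\cP+E-\tfrac12c^2,\qquad n:=q_x,
\]
where now $\cP=G\left((c-z)^2+\frac12z_x^2\right)$. From the formula for $R$ we have $(c-z)^2-\cP=\frac12R'(z)-q$. The definitions therefore give
\begin{equation}\label{e:space}
zz_x=p+n,\qquad p_x=\tfrac12z_x^2+\tfrac12R'(z)-q,
\end{equation}
while \eqref{e:weak} becomes
\begin{equation}\label{e:time}
z_t=zz_x-p=n,\qquad(z_x^2)_t-(zz_x^2)_x=(2q-R'(z))z_x.
\end{equation}
Comparing with \eqref{e:profile}, we see that the wave itself corresponds to $(z,p,q)=(Z,ZZ',0)$.

We also need the time derivatives of $p$ and $q$. Set
\begin{equation}\label{e:fwY}
f:=2(z-c)n+qz_x,\qquad w:=zz_x^2-R(z),\qquad Y:=-\partial_xGf-\tfrac12Gw.
\end{equation}
By \eqref{e:time} we have $\partial_t\left((c-z)^2+\frac12z_x^2\right)=f+\frac12w_x$, so that $\cP_t=Gf+\frac12\partial_xGw$.
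It follows that $p_t=Y+\frac12w$ and $Y_x=f-\cP_t$. Since $q_t=zn+\cP_t$, we obtain
\begin{equation}\label{e:pt}
p_t=Y+\tfrac12w,\qquad q_t+Y_x=f+zn.
\end{equation}
These formulas show that $z,p,q,Y$ are bounded, that $z_x,z_t,q_x,q_t,Y_x$ are bounded in $L^2_\ul$, and that $p_x,p_t$ are bounded in $L^1_\ul$, all uniformly in time.
In particular, $z$, $p$ and $q$ belong to $W^{1,1}_\loc\cap L^\infty$ as functions of $(x,t)$, so the chain rule applies to them. Finally, \eqref{e:space} and \eqref{e:pt} give
\begin{equation}\label{e:g}
g:=p_t-zp_x=Y+zq-\tfrac12\left(R(z)+zR'(z)\right),
\end{equation}
and hence $g_x\in L^1_\loc$.

\subsection{Derivation of the Conservation Law}

The chain rule does not cover products of $z$ with functions that are merely integrable. For these we use a commutator argument in the spirit of \cite{DL89}.

\begin{lemma}\label{L:product}
If $\mu,\nu\in L^1_\loc(\R\times(0,t_*))$ and $\mu_t-(z\mu)_x=\nu$, then $(z\mu)_t-(z^2\mu)_x=z\nu-p\mu$.
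\end{lemma}

\begin{proof}
Let $z^h=j_h*z$, where $j_h$ is a standard mollifier in $x$ supported in $[-h,h]$. By \eqref{e:time}, $z^h$ is Lipschitz in $(x,t)$, and so
\[
(z^h\mu)_t-(zz^h\mu)_x=z^h\nu+(z^h_t-zz^h_x)\mu.
\]
Moreover,
\[
z_t^h-zz_x^h=-j_h*p+\int j_h(x-y)\big(z(y,t)-z(x,t)\big)z_x(y,t)\,dy.
\]
By the Cauchy-Schwarz inequality, the last integral is at most $C\int_{x-h}^{x+h}z_x^2\,dy$ in absolute value. This is uniformly bounded and tends to zero pointwise as $h\to0$.
The lemma follows by dominated convergence.
\end{proof}

\begin{proposition}\label{P:law}
For every $s\in\R$ we have $\mathcal E_t=\mathcal J_x$ in distributions, where
\begin{align*}
\mathcal E&:=q^2+n^2+(s-z)\left(zz_x^2+R(z)\right),\\
\mathcal J&:=(s+2z-2c)q^2+sn^2-2qY+2(s-z)pz_t.
\end{align*}
\end{proposition}

\begin{proof}
Using $z_t=n=zz_x-p$, we write $\mathcal E=s\mathcal E_1+\mathcal E_2$ and $\mathcal J=s\mathcal J_1+\mathcal J_2$, with
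\begin{align*}
\mathcal E_1&=zz_x^2+R,&\mathcal J_1&=q^2+z^2z_x^2-p^2,\\
\mathcal E_2&=q^2+p^2-zR-p(z^2)_x,&\mathcal J_2&=2(z-c)q^2-2qY-p(z^2)_t.
\end{align*}
Lemma \ref{L:product} with $\mu=z_x^2$, followed by \eqref{e:space}, gives
\begin{align*}
\partial_t\mathcal E_1-\partial_x\mathcal J_1&=(2q-R')(p+n)-pz_x^2+R'n-2qn+2pp_x\\
&=p\left(2q-R'-z_x^2+2p_x\right)=0.
\end{align*}
Next, $\mu=p_x$ satisfies $\mu_t-(z\mu)_x=g_x$. Applying Lemma \ref{L:product} twice gives
\[
(z^2p_x)_t-(z^3p_x)_x=z^2g_x-2zpp_x.
\]
Since $(pz^2)_{xt}=(pz^2)_{tx}$ and $p_t=zp_x+g$, we deduce that
\[
\big(p(z^2)_x\big)_t-\big(p(z^2)_t\big)_x=(z^2p_t)_x-(z^2p_x)_t=2zz_xg+2zpp_x=2ng+2pp_t.
\]
Therefore, by \eqref{e:g} and then \eqref{e:pt},
\begin{align*}
\partial_t\mathcal E_2-\partial_x\mathcal J_2&=2q\left(q_t+Y_x-f\right)+n\left(2Y-R-zR'-2g\right)\\
&=2q\left(q_t+Y_x-f-zn\right)=0.\qedhere
\end{align*}
\end{proof}

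\begin{remark}
Up to a constant, $\frac12\mathcal E_1$ is the density of the usual action functional, whose Hessian at $\phi$ is $\mathcal L[\phi]$.
For decaying solutions, the conservation of its cubic part beyond wave breaking appears in \cite{GLW22}. The density $\mathcal E_2$ is quartic and nonlocal, and it corresponds to the next
conserved quantity in the CH hierarchy. It involves no more derivatives of $u$ than the energy does, which is why we can work in $H^1$.
\end{remark}

\section{Nonlinear Modulational Stability Theory}\label{s:positive}

The density $\mathcal E$ does not vanish on the wave. In this section we correct it so as to obtain \eqref{e:intro_law}, and we deduce that a defect
which is initially small remains small. From now on we fix
\[
s:=\tfrac12(z_1+z_2).
\]

\subsection{A Closed Form on the Phase Plane}

On the half-plane $\{(z,p):z>0\}$, define the function and the vector field
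\[
W:=\frac{p^2}z-R(z),\qquad X:=\tfrac12(W_p,-W_z)=\left(\frac pz,\ \frac{p^2}{2z^2}+\frac{R'(z)}2\right).
\]
By \eqref{e:profile}, the curve $\theta\mapsto(Z,ZZ')(\theta)$ is a periodic orbit $\Gamma\subset\{W=0\}$ of $X$ with minimal period $T$. In particular, $dW\ne0$ on $\Gamma$.
We can therefore extend the parameter $\theta$ to a smooth $\R/T\ZM$-valued function $\vartheta$ such that $(\vartheta,W)$ maps a neighborhood of $\Gamma$ in $\{0<z<z_3\}$
diffeomorphically onto $(\R/T\ZM)\times(-2\delta_0,2\delta_0)$, for some $\delta_0>0$. Then $d\vartheta(X)=1$ on $\Gamma$, and we may assume $d\vartheta(X)\ge\frac12$ on the whole neighborhood.

Let $\mathcal U$ be the closed annulus given in these coordinates by $|W|\le\delta$, where $\delta\in(0,\delta_0]$ will be fixed in Proposition \ref{P:positive}.
We take $\delta$ so small that
\begin{equation}\label{e:cuts}
z<s\ \text{ on }\ \mathcal U\cap\{\vartheta=0\},\qquad z>s\ \text{ on }\ \mathcal U\cap\{\vartheta=T/2\}.
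\end{equation}
Now introduce the functions
\[
B:=\frac1{z_3-z},\qquad A:=\frac B2\left(B-\frac1z\right),\qquad K:=\frac B2\left(B+\frac1z\right)=\frac{z_3}{2z(z_3-z)^2},
\]
and the one-form $\beta:=pA\,dz+B\,dp$. Note that $B'=B^2=A+K$, and that $BR=(z-z_1)(z_2-z)$ by \eqref{e:roots}. Hence
\begin{equation}\label{e:betaX}
\beta(X)=\frac{B^2p^2}{2z}+\frac{BR'}2=\frac{B^2W}2+\frac{(BR)'}2=s-z+\frac{B^2W}2.
\end{equation}

\begin{lemma}\label{L:closed}
There is a smooth function $\Sigma=\frac14AW^2+\cO(|W|^3)$ on a neighborhood of $\mathcal U$ such that the one-form
\[
\omega:=2(s-z)p\,dz-W\beta+\Sigma\,d\vartheta
\]
is closed.
\end{lemma}

\begin{proof}
For every one-form $\alpha$ we have $dW\wedge\alpha=2\alpha(X)\,dp\wedge dz$. Since $d\beta=(A-B^2)\,dp\wedge dz$, it follows from \eqref{e:betaX} that
\[
d\big(2(s-z)p\,dz-W\beta\big)=\big(2(s-z)-2\beta(X)-(A-B^2)W\big)\,dp\wedge dz=-AW\,dp\wedge dz.
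\]
In the coordinates $(\vartheta,W)$ we have $d(\Sigma\,d\vartheta)=2\Sigma_W\,d\vartheta(X)\,dp\wedge dz$. It therefore suffices to define $\Sigma$ by
$\Sigma_W=AW/(2\,d\vartheta(X))$ and $\Sigma|_{W=0}=0$. The expansion follows from $d\vartheta(X)=1+\cO(|W|)$.
\end{proof}

\subsection{A Positive Conserved Density}

We return to a conservative solution and write $\zeta(x,t):=(z,p)(x,t)$. We call a time $t$ \emph{admissible} if $\zeta(x,t)\in\mathcal U$ and $|q(x,t)|\le1$ for all $x\in\R$.
At admissible times we write $W$ for $W(\zeta)$ and define the \emph{defect}
\[
\rho:=\left(W^2+q^2+n^2\right)^{1/2}.
\]
The equations \eqref{e:space} then read
\begin{equation}\label{e:zetax}
\zeta_x=X(\zeta)+\left(\frac nz,\ \frac{pn}{z^2}-q+\frac{n^2}{2z^2}\right)=X(\zeta)+\cO(\rho+\rho^2).
\end{equation}
The corrected density and flux are
\[
\mathcal D:=\mathcal E-\omega(\zeta_x),\qquad\mathcal F:=\mathcal J-\omega(\zeta_t).
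\]

\begin{proposition}\label{P:positive}
If $\delta$ is sufficiently small, then at all admissible times
\begin{equation}\label{e:bounds}
C^{-1}\rho^2\le\mathcal D\le C\rho^2,\qquad|\mathcal F|\le C\left(\rho^2+G(\rho^2)\right).
\end{equation}
Furthermore, if all regular times in $[0,t_1]$ are admissible, then $\mathcal D_t=\mathcal F_x$ in distributions on $\R\times(0,t_1)$.
\end{proposition}

\begin{proof}
We begin with the density. By \eqref{e:space} we have $zz_x^2+R=n^2/z+2pz_x-W$, and so
\[
\mathcal D=q^2+\frac szn^2+W\big(\beta(\zeta_x)-(s-z)\big)-\Sigma\,d\vartheta(\zeta_x).
\]
From \eqref{e:betaX}, \eqref{e:zetax} and $A+B/z=K$ we find
\[
\beta(\zeta_x)-(s-z)=\frac{B^2W}2+\frac{Kpn}z-Bq+\frac{Bn^2}{2z^2},\qquad d\vartheta(\zeta_x)=1+\cO(\rho+\rho^2).
\]
Since $\frac12B^2-\frac14A=\frac14(B^2+K)$, this gives
\begin{align*}
\mathcal D&=q^2+\frac szn^2-BqW+\frac{Kp}znW+\frac{B^2+K}4W^2+\cO(|W|\rho^2)\\
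&=\left(q-\frac B2W\right)^2+\frac sz\left(n+\frac{Kp}{2s}W\right)^2+\frac K4\left(1-\frac{Kp^2}{sz}\right)W^2+\cO(|W|\rho^2),
\end{align*}
with an implied constant independent of $\delta$. On $\Gamma$ we have $p^2/z=R(z)$ and $z_1\le z\le z_2$. Therefore
\begin{equation}\label{e:key}
\frac{Kp^2}{sz}=\frac{z-z_1}z\cdot\frac{z_3(z_2-z)}{z_2(z_3-z)}\cdot\frac{z_2}{z_1+z_2}\le\frac{z_2}{z_1+z_2}<1\qquad\text{on }\Gamma,
\end{equation}
because the first two factors lie in $[0,1]$ by \eqref{e:roots}. As $K>0$, the three squares form a positive definite quadratic form in $(q,n,W)$, uniformly for $\zeta$ near $\Gamma$.
For small $\delta$ this form absorbs the remainder $\cO(\delta\rho^2)$, which proves the bounds on $\mathcal D$.

For the flux, the terms $2(s-z)pz_t$ cancel and leave
\[
\mathcal F=(s+2z-2c)q^2+sn^2-2qY+W\beta(\zeta_t)-\Sigma\,d\vartheta(\zeta_t),\qquad\zeta_t=\left(n,\,Y+\tfrac12w\right).
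\]
Since $w=W+(2pn+n^2)/z$, we see from \eqref{e:fwY} that $|f|+|w|\le C(\rho+\rho^2)$, and then from \eqref{e:G} that $|Y|\le C(\bar\rho+\bar\rho^2)$. Using $|q|+|W|\le C\min(1,\rho)$, we conclude that
\[
|\mathcal F|\le C\rho^2+C(|q|+|W|)\left(\rho+\rho^2+\bar\rho+\bar\rho^2\right)\le C\left(\rho^2+\bar\rho^2\right).
\]

By Proposition \ref{P:law}, it remains to show that $\partial_t\big(\omega(\zeta_x)\big)=\partial_x\big(\omega(\zeta_t)\big)$. This needs a short argument, because $\omega$ need not be exact and $p$ need not be continuous.
However, $z$ is continuous. By \eqref{e:cuts}, each point of $\R\times(0,t_1)$ thus has a neighborhood on which $\zeta$ takes its values, almost everywhere, in a compact subset of
either $\mathcal U\setminus\{\vartheta=0\}$ or $\mathcal U\setminus\{\vartheta=T/2\}$. Near such a compact set, Lemma \ref{L:closed} gives $\omega=dS$ for some $S\in C_c^\infty(\R^2)$.
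As $\zeta\in W^{1,1}_\loc$, we have $\omega(\zeta_x)=S(\zeta)_x$ and $\omega(\zeta_t)=S(\zeta)_t$ on that neighborhood, and the claim follows.
\end{proof}

\subsection{Propagation of Smallness}

We now fix $\delta$ and turn Proposition \ref{P:positive} into an a priori estimate, valid in each of our three settings.

\begin{lemma}\label{L:apriori}
If all regular times in $[0,t_1]$ are admissible, then $\|\rho(t)\|_0\le C\Lambda(t)\|\rho(0)\|_0$ for all $t\in\cR\cap[0,t_1]$.
\end{lemma}

\begin{proof}
For $y\in\R$ and $L\ge2$, the weight $\chi(x)=e^{-|x-y|/L}$ satisfies $|\chi'|\le\chi/L$ and $G\chi\le2\chi$. It may be used as a test function, because $\mathcal D$ and $\mathcal F$ are bounded in $L^1_\ul$.
Also, $\mathcal D$ is a quadratic polynomial in $n$ whose coefficients are continuous functions of $(z,p,q)$, so $t\mapsto\int\chi\mathcal D\,dx$ is continuous on $\cR\cap[0,t_1]$.
For every $t$ in this set, Proposition \ref{P:positive} thus gives
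\[
\int\chi\mathcal D(t)\,dx-\int\chi\mathcal D(0)\,dx=-\int_0^t\!\!\int\chi'\mathcal F\,dx\,dt'\le\frac CL\int_0^t\!\!\int\chi\mathcal D\,dx\,dt'.
\]
By Gr\"onwall's inequality and \eqref{e:bounds},
\[
\int e^{-|x-y|/L}\rho(x,t)^2dx\le Ce^{Ct/L}\int e^{-|x-y|/L}\rho(x,0)^2dx.
\]
On the line, let $L\to\infty$. On the circle, divide by $2L$ and let $L\to\infty$, so that each integral converges to the mean of $\rho^2$. In the uniformly local setting, take $L=2+t$ and the supremum over $y$.
\end{proof}

We must still show that admissibility persists. At a breaking time $p$ may develop a jump in $x$, so the usual continuity argument is not available. We use a one-sided bound on $p_x$ instead.

\begin{lemma}\label{L:persist}
There is an $\eta\in(0,1]$, depending only on $\phi$, with the following property. For each conservative solution on $[0,t_*]$ there is a $\tau>0$ such that, if $t_0\in\cR$ is admissible and
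$\|\rho(t_0)\|_{L^2_\ul}\le\eta$, then every $t\in\cR\cap[t_0,t_0+\tau]$ is admissible.
\end{lemma}

\begin{proof}
At time $t_0$ we have $|q_x|\le\rho$. By \eqref{e:zetax} and $dW(X)=0$, we also have $|W_x|\le C(\rho+\rho^2)$ and $|p_x|\le C(1+\rho^2)$. Integrating over unit intervals gives $|q|+|W|\le C\eta$, and hence
\[
|q(x,t_0)|+\operatorname{dist}(\zeta(x,t_0),\Gamma)\le C\eta\qquad\text{for all }x.
\]
Let $C_u$ denote constants that may also depend on $\sup_t\|u(t)\|_{H^1_\ul}$, and let $h=\sqrt\tau\le1$. The first derivatives of $z$ and $q$ are bounded in $L^2_\ul$.
Comparing $z$ and $q$ with their averages over intervals of length $\tau$, we see that they change by at most $C_uh$ between $(x,t_0)$ and $(x,t)$.
Next, $p_x\ge-C_u$ by \eqref{e:space}, and $p_t$ is bounded in $L^1_\ul$. Therefore
\[
p(x,t)\le\frac1h\int_x^{x+h}p(y,t)\,dy+C_uh\le\frac1h\int_x^{x+h}p(y,t_0)\,dy+C_uh\le p(x,t_0)+C\eta^2+C_uh.
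\]
Averaging over $[x-h,x]$ gives the matching lower bound. Altogether,
\[
|q(x,t)|+\operatorname{dist}(\zeta(x,t),\Gamma)\le C\eta+C_u\sqrt\tau.
\]
Since $\mathcal U$ is a neighborhood of $\Gamma$, it suffices to choose first $\eta$ and then $\tau$ small.
\end{proof}

Combining the two lemmas yields the main result of this section.

\begin{theorem}\label{t:defect}
There is an $\eta_0>0$, depending only on $\phi$, such that the following holds in each of the three settings. Let $u$ be a conservative solution on $[0,t_*]$ for which $t=0$ is admissible and
$\Lambda(t_*)\|\rho(0)\|_0\le\eta_0$. Then every $t\in\cR$ is admissible, and
\[
\|\rho(t)\|_0\le C\Lambda(t)\|\rho(0)\|_0.
\]
\end{theorem}

\begin{proof}
Suppose that $t_0\in\cR$ and that all regular times in $[0,t_0]$ are admissible, as is the case for $t_0=0$. If $\eta_0$ is small, Lemma \ref{L:apriori} and \eqref{e:G} give $\|\rho(t_0)\|_{L^2_\ul}\le\eta$.
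By Lemma \ref{L:persist}, all regular times up to $t_0+\tau$ are admissible. If $t_0+\tau<t_*$, we repeat the argument from a regular time in $(t_0+\tau/2,t_0+\tau)$.
Finitely many steps cover $[0,t_*]$, and the estimate then follows from Lemma \ref{L:apriori}.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:ul}}\label{s:proof}

In this section we compare the defect with the distance to a modulated wave, which proves the nonlinear statements. We then deduce the statements on the spectrum and on sharpness.

\subsection{Nonlinear Stability}

We prove Theorem \ref{T:main}(ii) and Theorem \ref{T:ul} together. Let $\eps=\|v_0\|_1+\|\psi_0'\|_0$, suppose that $\Lambda(t_*)\eps\le\eps_0$ with $\eps_0$ small, and let $u$ be a conservative solution on $[0,t_*]$ with data $u_0$.

\medskip\noindent
\emph{Step 1: The initial defect.} We work at $t=0$. Set $r:=|v_0|+|v_0'|+|\psi_0'|$ and $(\tilde z,\tilde p):=(Z,ZZ')(x+\psi_0)\in\Gamma$.
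Then $z=\tilde z-v_0$ and $z_x=Z'(x+\psi_0)+\cO(r)$. Since $|v_0|\le C\eps$, it follows from \eqref{e:profile} that
\[
f_1:=zz_x-\tilde p=\cO(r),\qquad f_2:=\tfrac12z_x^2+\tfrac12R'(z)-\tilde p_x=\cO(r+r^2).
\]
By \eqref{e:space}, the bounded function $q$ solves $q-q_{xx}=f_2-\partial_xf_1$. Hence
\[
q=Gf_2-\partial_xGf_1,\qquad n=f_1-Gf_1+\partial_xGf_2,\qquad p-\tilde p=f_1-n=Gf_1-\partial_xGf_2.
\]
By \eqref{e:G} we have $\bar r\le C\eps$, and so $|q|+|p-\tilde p|\le C\bar r$ and $|n|\le C(r+\bar r)$. Thus $t=0$ is admissible. As $W(\tilde z,\tilde p)=0$, we also get
$\rho\le C(r+\bar r)$, so that $\|\rho(0)\|_0\le C\eps$. Theorem \ref{t:defect} now shows that all regular times are admissible and that
\begin{equation}\label{e:rho}
\|\rho(t)\|_0\le C\Lambda(t)\eps\qquad\text{for all }t\in\cR.
\end{equation}

\medskip\noindent
\emph{Step 2: Local distance to the wave.} For $j\in\ZM$, let $I_j=[jT,(j+2)T]$ and
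\[
\Delta_j(t):=\min_{\theta\in\R}\|z(t)-Z(\cdot+\theta)\|_{H^1(I_j)}.
\]
Fix $t\in\cR$, and let $\Theta:\R\to\R$ be a continuous lift of $\vartheta(\zeta(\cdot,t))$. Then $\zeta=(Z,ZZ')(\Theta)+\cO(|W|)$. Together with \eqref{e:zetax}, this gives
\[
z=Z(\Theta)+\cO(\rho),\qquad z_x=Z'(\Theta)+\cO(\rho),\qquad\Theta_x=1+\cO(\rho+\rho^2).
\]
Since $\|\rho\|_{L^2(I_j)}\le C$, the oscillation of $\Theta(x)-x$ on $I_j$ is at most $C\|\rho\|_{L^2(I_j)}$. Hence $\Delta_j(t)\le C\|\rho(t)\|_{L^2(I_j)}$.
Let $\|\cdot\|_\ell$ denote the norm of $\ell^2(\ZM)$, $\ell^2(\ZM/N\ZM)$ or $\ell^\infty(\ZM)$, according to the setting. Then \eqref{e:rho} yields
\begin{equation}\label{e:Delta}
\|\Delta(t)\|_\ell\le C\Lambda(t)\eps.
\end{equation}
Each $\Delta_j$ is lower semicontinuous in $t$, because $z$ is weakly continuous in $H^1_\loc$ and $\theta$ may be restricted to $[0,T]$.
As $\cR$ is dense, Fatou's lemma extends \eqref{e:Delta} to all $t\in[0,t_*]$.

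\medskip\noindent
\emph{Step 3: The phase.} We read off the phase from the windowed Fourier coefficient
\[
\hat z(x,t):=\frac1{\widehat Z}\int_x^{x+T}z(y,t)e^{-2\pi iy/T}dy,
\]
which is well defined by \eqref{e:Zhat} and continuous in $(x,t)$. If $z=Z(\cdot+\theta)$, then $\hat z=e^{2\pi i\theta/T}$. Hence, if $\theta_j$ attains the minimum in $\Delta_j(t)$ and $J_j=[jT,(j+1)T]$, then
\[
\|\hat z(t)-e^{2\pi i\theta_j/T}\|_{H^2(J_j)}\le C\Delta_j(t)\le C\eps_0.
\]
In particular $|\hat z|\ge\frac12$, and we may define $\psi:=\frac T{2\pi}\arg\hat z$ as a continuous function on $\R\times[0,t_*]$. After changing $\theta_j$ by a multiple of $T$, we have
$\|\psi(t)-\theta_j\|_{H^2(J_j)}\le C\Delta_j(t)$. It follows that
\[
\|z(t)-Z(\cdot+\psi(\cdot,t))\|_{H^1(J_j)}+\|\psi_x(t)\|_{H^1(J_j)}\le C\Delta_j(t).
\]
By \eqref{e:Delta}, the first two terms in \eqref{e:main} are therefore bounded by $C\Lambda(t)\eps$.

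Since $z_t=n$, the function $\psi$ is Lipschitz in $t$ and $|\psi_t|\le C\int_x^{x+T}\rho\,dy$. By \eqref{e:rho}, $\|\psi_t(t)\|_0\le C\Lambda(t)\eps$ for almost every $t$.
At $t=0$ we have $|\hat z(x,0)-e^{2\pi i\psi_0(x)/T}|\le C\int_x^{x+T}r\,dy$. We can thus choose the branch of the argument so that
\[
|\psi(x,0)-\psi_0(x)|\le C\int_x^{x+T}r\,dy,\qquad\text{and hence}\qquad\|\psi(0)-\psi_0\|_0\le C\eps.
\]
Integrating in time bounds the third term in \eqref{e:main}. In the periodic setting, $\psi(x+NT,t)-\psi(x,t)$ is continuous, takes values in $T\ZM$, and is $\cO(\eps)$ at $t=0$.
It therefore vanishes, so $\psi$ is a function on the circle.

\medskip\noindent
\emph{Step 4: Existence.} By \eqref{e:Delta}, any conservative solution with data $u_0$ on an interval $[0,t_1]$ with $\Lambda(t_1)\eps\le\eps_0$ satisfies $\|u(t)\|_{H^1_\ul}\le M$, where $M$ depends only on $\phi$.
Applying Proposition \ref{P:exist} at a regular time in $(t_1-\tau_M/2,t_1]$, we obtain a conservative solution on $[0,t_1+\tau_M/2]$. Starting from $t_1=0$ and iterating, we reach $t_*$ in the uniformly local setting,
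and we obtain a global solution in the other two. For a global solution, the phase in Step 3 does not depend on $t_*$, so the estimates hold on $[0,\infty)$.
This proves Theorem \ref{T:main}(ii) and Theorem \ref{T:ul}.

\subsection{Spectral Stability}

Write $\mathcal A=\mathcal A[\phi]$ and $\mathcal L=\mathcal L[\phi]$. A direct computation from \eqref{e:A} gives
\[
\mathcal Av=(Zv)_x-\partial_xG(2\phi v+\phi'v_x).
\]
Thus $\mathcal A$ is the sum of $Z\partial_x$ and a bounded operator on $L^2(\R)$. Since $Z\ge z_1>0$, it has domain $H^1(\R)$ and generates a $C_0$-group on $L^2(\R)$.

Let $u$ be a solution as in Theorem \ref{T:main}(ii) with $\Omega=\R$ and $\psi_0=0$, and set $v(t):=u(\cdot+ct,t)-\phi$. By \eqref{e:main},
\begin{equation}\label{e:vbound}
\|v(t)\|_{H^1}\le C(1+t)\|v_0\|_{H^1}.
\end{equation}
By \eqref{e:weak} we have $v_t=\mathcal Av+\mathcal N(v)$, where $\mathcal N(v)=-vv_x-\partial_xG(v^2+\frac12v_x^2)$. From \eqref{e:G},
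\begin{equation}\label{e:N}
\|\mathcal N(v)\|_{L^2}\le C\|v\|_{H^1_\ul}\|v\|_{H^1}.
\end{equation}
Hence $v$ is a strong solution in $L^2(\R)$, and
\begin{equation}\label{e:duhamel}
v(t)=e^{t\mathcal A}v_0+\int_0^te^{(t-t')\mathcal A}\mathcal N(v(t'))\,dt'.
\end{equation}

Now take $v_0=\eps V_0$ with $V_0$ real and $\|V_0\|_{H^1}=1$, fix $t\ge0$, and let $\eps\to0$. By \eqref{e:vbound}--\eqref{e:duhamel}, $v(t)/\eps\to e^{t\mathcal A}V_0$ in $L^2$.
Weak lower semicontinuity and \eqref{e:vbound} then give $\|e^{t\mathcal A}V_0\|_{H^1}\le C(1+t)$. The operator $\mathcal A$ is real and anticommutes with the reflection $x\mapsto-x$, so
\[
\|e^{t\mathcal A}\|_{H^1\to H^1}\le C(1+|t|)\qquad\text{for all }t\in\R.
\]
For large $\lambda_0>0$, the map $\mathcal A-\lambda_0:H^1\to L^2$ is an isomorphism that commutes with the group. The same bound therefore holds on $L^2(\R)$.
Taking Laplace transforms shows that every $\lambda$ with $\operatorname{Re}\lambda\ne0$ lies in the resolvent set.

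For the reverse inclusion we use a symmetry argument familiar from the generalized KdV equation \cite{BJ10}. Let $\lambda\in i\R$. The equation $\lambda(1-\partial_x^2)V=\partial_x\mathcal LV$ is a regular third-order ODE
with $T$-periodic coefficients, and it is invariant under $V(x)\mapsto\overline{V(-x)}$. Its three Floquet multipliers, counted with multiplicity, are thus permuted by $\mu\mapsto1/\bar\mu$.
One of them must have modulus one, so there is a solution $V\ne0$ such that $|V|$ is periodic and all derivatives of $V$ are bounded.
Fix a real $\chi\in C_c^\infty(\R)\setminus\{0\}$ and set $\chi_L=\chi(\cdot/L)$. As $L\to\infty$, the norm $\|\chi_LV\|_{L^2}$ tends to infinity. On the other hand,
\[
(\mathcal A-\lambda)(\chi_LV)=G\left(\partial_x\mathcal L-\lambda(1-\partial_x^2)\right)(\chi_LV)\to0\quad\text{in }L^2,
\]
since every surviving term contains a derivative of $\chi_L$. Hence $\lambda$ lies in the spectrum, which proves Theorem \ref{T:main}(i).

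\subsection{Sharpness}

For every $\gamma$, the function $\gamma\phi(x-\gamma ct)$ solves \eqref{e:ch}. Differentiating at $\gamma=1$ shows that $V:=\phi-ct\phi'$ solves $(1-\partial_x^2)V_t=\partial_x\mathcal LV$.
Fix $\eps\in(0,\eps_0]$ and $t_*>0$. Let $V_L:=\gamma_L\chi_LV$, where $\gamma_L>0$ is chosen so that $\|V_L(0)\|_{H^1}=\eps$. Note that $\gamma_L\to0$ as $L\to\infty$.
As above, $\partial_tV_L-\mathcal AV_L\to0$ in $L^2$, uniformly on $[0,t_*]$.

Let $v_L$ be the perturbation corresponding to any global conservative solution with data $\phi+V_L(0)$. On $[0,t_*]$ it is bounded in $H^1$ by \eqref{e:vbound}.
Since $\|V_L(0)\|_{H^1_\ul}\to0$, Theorem \ref{T:ul} shows that $\|v_L\|_{H^1_\ul}\to0$ uniformly on $[0,t_*]$. By \eqref{e:N} and Duhamel's formula, $\|v_L(t_*)-V_L(t_*)\|_{L^2}\to0$,
uniformly in the choice of solution. Finally, $\phi$ and $\phi'$ are orthogonal in $L^2(0,T)$, so
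\[
\lim_{L\to\infty}\|V_L(t_*)\|_{L^2(\R)}=\eps\,\frac{\|\phi-ct_*\phi'\|_{L^2(0,T)}}{\|\phi\|_{H^1(0,T)}}\ge\frac{c\,\|\phi'\|_{L^2(0,T)}}{\|\phi\|_{H^1(0,T)}}\,\eps t_*.
\]
Taking $L$ large gives Theorem \ref{T:main}(iii), and the proof of Theorem \ref{T:main} is complete.

\appendix
\section{Local Existence for Non-Decaying Data}\label{a:exist}

Here we prove Proposition \ref{P:exist}, following \cite{BC07,HR07} but working in spaces of bounded functions.
Let $y_0$ be the inverse of $x\mapsto x+\int_0^x(u_0')^2$, and set $U_0=u_0\circ y_0$ and $\kappa_0=1-y_0'$. Almost everywhere,
\[
0<y_0'\le1,\qquad\kappa_0=u_0'(y_0)^2\,y_0',\qquad y_0'\kappa_0=(U_0')^2.
\]
Moreover, $|\xi-\xi'|\le(1+M^2)(|y_0(\xi)-y_0(\xi')|+1)$ for all $\xi,\xi'$. With these initial values, consider the system
\begin{equation}\label{e:lag}
y_t=U,\qquad U_t=-\mathsf Q,\qquad\kappa_t=2(U^2-\mathsf P)U_\xi,
\end{equation}
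where $k(\xi,\xi'):=\exp\big(-\operatorname{sgn}(\xi-\xi')(y(\xi)-y(\xi'))\big)$ and
\[
\mathsf P:=\frac14\int k(\xi,\xi')\,(2U^2y_\xi+\kappa)(\xi')\,d\xi',\qquad
\mathsf Q:=-\frac14\int\operatorname{sgn}(\xi-\xi')\,k(\xi,\xi')\,(2U^2y_\xi+\kappa)(\xi')\,d\xi'.
\]
We have
\[
k(\xi,\xi')\le e^{1+2\|y-y_0\|_{L^\infty}}e^{-|\xi-\xi'|/(1+M^2)},\qquad-\mathsf Q_\xi=\tfrac12\kappa+(U^2-\mathsf P)y_\xi.
\]
Hence the right-hand side of \eqref{e:lag} is a Lipschitz function of $(y-y_0,U,\kappa)$ on each ball of $W^{1,\infty}\times W^{1,\infty}\times L^\infty$, with constants depending only on $M$ and the radius.
Picard's theorem gives a unique solution on an interval $[0,\tau_M]$, with bounds depending only on $M$.

For almost every $\xi$, the triple $(y_\xi,U_\xi,\kappa)$ solves the linear system
\[
\partial_ty_\xi=U_\xi,\qquad\partial_tU_\xi=\tfrac12\kappa+(U^2-\mathsf P)y_\xi,\qquad\partial_t\kappa=2(U^2-\mathsf P)U_\xi,
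\]
which preserves the relation $y_\xi\kappa=U_\xi^2$. Initially $y_\xi+\kappa=1$, so after decreasing $\tau_M$ we have $y_\xi+\kappa\ge\frac12$. It follows that $y_\xi\ge0$ and $\kappa\ge0$.
If $y_\xi(\xi,t)=0$, then $U_\xi=0$ and $\partial_tU_\xi=\kappa/2>0$ at that point. The zeros of $t\mapsto y_\xi(\xi,t)$ are therefore isolated.
By Fubini's theorem, for $t=0$ and for almost every other $t$, we have $y_\xi(\cdot,t)>0$ almost everywhere. Call such times good.

For every $t$ the map $y(\cdot,t)$ is non-decreasing and onto, and the preimages of unit intervals have uniformly bounded length. By the Cauchy-Schwarz inequality,
\[
|U(\xi)-U(\xi')|^2\le\big(y(\xi)-y(\xi')\big)\int_{\xi'}^\xi\kappa\qquad\text{for }\xi'<\xi.
\]
Hence $u(y(\xi,t),t):=U(\xi,t)$ is well defined, and $u(t)$ is bounded in $H^1_\ul$ by F.~Riesz's characterization of $H^1$ through difference quotients on partitions.
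The function $u$ is continuous, since $(\xi,t)\mapsto(y,t)$ is a proper continuous surjection. At good times the chain rule and the change of variables $x=y(\xi,t)$ give
\[
U_\xi=u_x(y)y_\xi,\qquad\kappa=u_x(y)^2y_\xi,\qquad\mathsf P=\cP(y),\qquad\mathsf Q=\cP_x(y).
\]
Now, for $\chi\in C_c^\infty(\R)$, the system \eqref{e:lag} yields
\begin{align*}
\frac d{dt}\int\chi(y)Uy_\xi\,d\xi&=\int\left(\chi'(y)U^2y_\xi+\chi(y)(UU_\xi-\mathsf Qy_\xi)\right)d\xi,\\
\frac d{dt}\int\chi(y)\kappa\,d\xi&=\int\left(\chi'(y)U\kappa+2\chi(y)(U^2-\mathsf P)U_\xi\right)d\xi.
\end{align*}
We integrate these in time and change variables at good times. The first identity gives the first equation in \eqref{e:weak}, and the second gives \eqref{e:energy} at every good time.
Thus $u$ is a conservative solution.

Finally, suppose that $u_0$ has period $L$, and let $L'=L+\int_0^L(u_0')^2$. Both \eqref{e:lag} and its initial values are invariant under $(y,U,\kappa)(\xi)\mapsto(y-L,U,\kappa)(\xi+L')$.
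By uniqueness in Picard's theorem so is the solution, and hence $u$ has period $L$. \qed

\end{document}
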